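\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks,linkcolor=red,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\E{\mathbb{E}}
\def\PP{\mathbb{P}}
\def\QQ{\mathbb{Q}}
\def\XX{\mathcal{X}}
\def\GG{\mathcal{G}}
\def\KK{\mathcal{K}}

\title[The Kaplan--Yorke formula for metric mean dimension]{On the Kaplan--Yorke formula for measure-theoretic metric mean dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Kaplan--Yorke formula in infinite volume. Consider a lattice of $C^1$ maps with a finite range interaction of any strength, driven by a non-degenerate local noise which may be arbitrarily weak. For every ergodic stationary state with positive Lyapunov exponents, the entropy per site of the sample measures at scale $\epsilon$, divided by $\log\frac1\epsilon$, converges to the Lyapunov dimension per site. This determines the growth rate of the Katok and Brin--Katok entropies which appear in the variational principles for metric mean dimension. No hyperbolicity, invertibility or mixing is assumed.
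\end{abstract}

\maketitle

\section{Introduction}

Metric mean dimension \cite{LW} counts the parameters per site of an infinite dimensional system. The variational principles of Lindenstrauss and Tsukamoto \cite{LT}, Gutman and \'Spiewak \cite{GS} and Shi \cite{Shi,Shi2} express it through invariant measures. For example, Shi \cite{Shi} proved that
$$
\overline{\rm mdim}_M=\limsup_{\epsilon\to0}\ \sup_{\mu\ \rm ergodic}\frac{h^{BK}_\mu(\epsilon)}{\log\frac1\epsilon},
$$
where $h_\mu^{BK}(\epsilon)$ is the Brin--Katok entropy at scale $\epsilon$. Relative and random versions are in \cite{Wu,WCY}. These results identify the ratio $h^{BK}_\mu(\epsilon)/\log\frac1\epsilon$ as the measure-theoretic counterpart of metric mean dimension. They do not say whether it converges for the measures that a system naturally produces, or to what value. Tsukamoto \cite{Tsu} has pursued this question for Brody curves, guided by the analogy with smooth ergodic theory.

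For spatially extended chaos there is a long-standing prediction. The Kaplan--Yorke formula \cite{KY} computes the dimension of a typical attractor from its Lyapunov exponents. In large volume the exponents should have a density \cite{Rue}, and the formula should give the dimension per unit volume. It is routinely used in this way in numerical work; see \cite{Gra,PP}. In finite dimension, the upper bound goes back to Douady and Oesterl\'e \cite{DO} and Ledrappier \cite{Led}, and Ledrappier and Young \cite{LY} proved equality for sufficiently random diffeomorphisms. Their theorem does not transfer to infinite volume, because in mean dimension the volume tends to infinity \emph{before} $\epsilon$ tends to zero. In that order of limits, Collet and Eckmann \cite{CE} showed that the $\epsilon$-entropy per unit length of the Ginzburg--Landau attractor is of order $\log\frac1\epsilon$. We know of no previous proof of the Kaplan--Yorke equality for a general class of interacting systems in infinite volume.

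Our main result, Theorem \ref{thm:main}, is this equality for lattice systems with local noise. Let $h_\mu(t)$ be the entropy per site of the sample measures at scale $e^{-t}$, and let $N_\mu$ be the density of Lyapunov exponents. If $N_\mu((0,\infty))>0$, then
$$
\lim_{t\to\infty}\frac{h_\mu(t)}{t}=\inf_{v>0}\int(1+v\lambda)^+\,dN_\mu(\lambda).
$$
The right-hand side is the Kaplan--Yorke dimension per site. The hypothesis on the noise is a local form of the two-point hypothesis of \cite{LY}. Every $C^1$ lattice map of finite range on a product of tori satisfies it after an arbitrarily small random perturbation of the same range (Example \ref{ex:noise}). We do not treat deterministic systems.

The upper bound is a covering argument, given in Section \ref{sec:upper}. For the lower bound we regard $h_\mu(t)$ as the relative entropy needed to bring two orbits within distance $e^{-t}$ at every site. In Section \ref{sec:chains} we extract from the derivative a family of particles moving on the lattice, as in the path expansion of determinants \cite{GV}. In Section \ref{sec:cost} we show that each particle pays for the approach of the two orbits along its own path. The local estimate there is a variant of Falconer's singular value estimate \cite{Fal}. The payments telescope along the paths, so the orbits may approach at different rates in different places. Section \ref{sec:formula} completes the proof.

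\section{Preliminaries}

\subsection{Random lattice systems}
Fix integers $k,m,R\ge1$. Let $M=\R^m/\Z^m$, $\XX=M^{\Z^k}$ and $U=\{-R,\dots,R\}^k$. We write $|y-y'|$ for the maximum distance on $M$ and on its finite powers. For $\Lambda\subset\Z^k$, let $\Lambda^r$ be its $r$-neighborhood in the maximum norm. The symbol $\lim_\Lambda$ denotes a limit along growing cubes.

Let $W$ be a compact metric space with a probability measure $\nu$. Let $f:W\times M^U\to M$ be continuous, and differentiable in the second variable with jointly continuous derivative. We assume throughout that the noise is \emph{non-degenerate}:

\smallskip
\begin{itemize}
\item[(N)] There is $C$ such that for all distinct $y,y'\in M^U$, the law of $(f(w,y),f(w,y'))$ under $\nu$ has a density on $M\times M$ bounded by $C|y-y'|^{-m}$.
\end{itemize}
\smallskip

Let $\omega=(\omega_{n,i})_{n\in\Z,\,i\in\Z^k}$ be independent variables of law $\nu$. The dynamics on $\XX$ is
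\begin{equation}\label{eq:dyn}
x_{n+1,i}=f\big(\omega_{n,i},(x_{n,i+j})_{j\in U}\big).
\end{equation}
The letter $C$ denotes constants depending only on this system. Further dependence is shown by subscripts.

A \emph{stationary state} is a shift-invariant probability measure $\mu$ on $\XX$ which is stationary for the Markov chain \eqref{eq:dyn}. It defines a process $(x_n,\omega_n)_{n\in\Z}$ which is stationary under $\Z^{1+k}$. We call $\mu$ \emph{ergodic} if this $\Z^{1+k}$-action is ergodic. The stationary states form a nonempty compact convex set whose extreme points are ergodic. From now on $\mu$ is an ergodic stationary state.

Taking $|y-y'|=\frac12$ in (N), we see that $f(w,y)$ has a bounded density. Hence
\begin{equation}\label{eq:density}
\text{the marginal of $\mu$ on $M^\Lambda$ has density at most } C^{|\Lambda|}.
\end{equation}
The \emph{sample measure} $\mu_\omega$ is the conditional law of $x_0$ given $\omega$. It depends only on $(\omega_n)_{n<0}$.

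\subsection{Entropy at a fixed scale}
For $t\ge0$, let $P_t$ be the partition of $M$ into cubes of side $1/\lceil e^t\rceil$. We also apply $P_t$ sitewise to configurations. Define
$$
h_\mu(t)=\lim_\Lambda\frac1{|\Lambda|}H\big(P_t(x_0|_\Lambda)\,\big|\,\omega\big).
$$
The limit exists by subadditivity. Moreover, $|h_\mu(t)-h_\mu(t')|\le C(1+|t-t'|)$.

We use the relative Shannon--McMillan--Breiman theorem; see \cite{WZ}, and \cite{Bog} for the last assertion.

\begin{thm}\label{thm:SMB}
Consider an ergodic $\Z^r$-action, an invariant $\sigma$-algebra $\GG$ and a finite partition. Let $\xi_Q$ be the name on a box $Q$, and let $\iota_Q$ be minus the logarithm of its conditional probability given $\GG$. Put $h=\inf_Q H(\xi_Q|\GG)/|Q|$. Then $\iota_Q/|Q|\to h$ in $L^1$ along growing cubes. If $r=1$ and $Q=[0,n)$, the convergence is also almost sure.
\end{thm}

For $k=1$, equip $\XX$ with the shift and the metric $d(x,y)=\sum_i2^{-|i|}|x_i-y_i|$. Let $B_n(x,\epsilon)$ denote the Bowen balls. As in \cite{Shi}, put
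$$
h^{BK}_{\mu_\omega}(x,\epsilon)=\limsup_{n\to\infty}-\frac1n\log\mu_\omega(B_n(x,\epsilon)).
$$
For $\delta\in(0,1)$, let $h^K_{\mu_\omega}(\epsilon,\delta)$ be the upper exponential growth rate of the least number of such balls whose union has $\mu_\omega$-measure larger than $\delta$.

\begin{lem}\label{lem:BK}
Let $k=1$ and suppose that $\mu$ is ergodic for the shift alone. Then for almost every $\omega$ and $\mu_\omega$-almost every $x$, both $h^{BK}_{\mu_\omega}(x,e^{-t})$ and $h^K_{\mu_\omega}(e^{-t},\delta)$ differ from $h_\mu(t)$ by at most $C$, for all $t\ge0$.
\end{lem}
\begin{proof}
By monotonicity it suffices to treat integer $t$. For each $n$, the law of $(x_{-n},(\omega_j)_{j\ge-n})$ is the product of $\mu$ and a Bernoulli measure. So the whole process is ergodic for the shift, and Theorem \ref{thm:SMB} applies with $r=1$.

The ball $B_n(x,e^{-t})$ contains the $P_{t+2}$-cylinder of $x$ on $[-s,n+s]$, where $s$ depends only on $t$. This gives both upper bounds. The ball is contained in the union $\widehat P(x)$ of at most $C^n$ cylinders of $P_t$ on $[0,n)$ which neighbor the cylinder $P(x)$ of $x$. This gives the lower bound for $h^K$. Finally,
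$$
\int\frac{\mu_\omega(\widehat P(x))}{\mu_\omega(P(x))}\,d\mu_\omega(x)\le C^n,
$$
and the Borel--Cantelli lemma gives the lower bound for $h^{BK}$.
\end{proof}

\subsection{Lyapunov density and Lyapunov dimension}
We call the elements of $\Z^k\times\{1,\dots,m\}$ \emph{slots}. Let $A_{p,n}$ be the derivative of $x_n$ with respect to $x_p$ along the stationary process. It is a matrix indexed by slots, of range $R(n-p)$ and norm at most $e^{C(n-p)}$. Let $A_{p,n}[\Lambda]$ consist of its rows over $\Lambda$, with the zero columns deleted. For a finite matrix $A$ with singular values $s_l$, define
\begin{equation}\label{eq:Phi}
\Phi(A)=\frac12\log\det(1+AA^*)=\frac12\sum_l\log(1+s_l^2)=\frac12\log\sum_{I,J}(\det A_{JI})^2.
\end{equation}
Here $A_{JI}$ is the square submatrix with rows $J$ and columns $I$, and the empty minor is $1$. For $b\in\R$, put
$$
\Phi_b(p,n,\Lambda)=\Phi\big(e^{-b(n-p)}A_{p,n}[\Lambda]\big).
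$$
This is increasing in $\Lambda$, and subadditive in $\Lambda$ by Fischer's inequality. Since $\Phi(AA')\le\Phi(A)+\Phi(A')$, we also have
\begin{equation}\label{eq:subadd}
\Phi_b(p,n,\Lambda)\le\Phi_b(q,n,\Lambda)+\Phi_b(p,q,\Lambda^{R(n-q)}),\qquad p<q<n.
\end{equation}
So the following limits exist, and both are infima:
$$
\phi_n(b)=\lim_\Lambda\frac{\E\Phi_b(0,n,\Lambda)}{|\Lambda|},\qquad L(b)=\lim_{n\to\infty}\frac{\phi_n(b)}n.
$$
If $s_l$ are the singular values of $A_{0,n}[\Lambda]$, then $\frac1n\Phi_b(0,n,\Lambda)$ differs from $\sum_l(\frac1n\log s_l-b)^+$ by at most $m|\Lambda|/n$. Thus $L$ is convex, nonincreasing and $m$-Lipschitz, and it vanishes for large $b$. Hence
$$
L(b)=\int(\lambda-b)^+\,dN_\mu(\lambda)
$$
for a unique measure $N_\mu$ on $\R$ of mass at most $m$. This is the \emph{Lyapunov density}, the limit distribution per site of the numbers $\frac1n\log s_l$. Any missing mass belongs to the exponent $-\infty$. See \cite{BHL} for a multiplicative ergodic theorem with such distributions; we shall not need it.

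The \emph{Lyapunov dimension per site} is
$$
\dim_L(\mu)=\inf_{a>0}\frac{L(-a)}a=\inf_{v>0}\int(1+v\lambda)^+\,dN_\mu(\lambda).
$$
Equivalently, it is the largest $D$ such that the top exponents of total mass $D$ have nonnegative sum. This is the recipe of Kaplan and Yorke.

We call $b$ \emph{regular} if it is not an atom of $N_\mu$. For regular $b$, put
$$
D_b=N_\mu((b,\infty))=-L'(b),\qquad \chi_b=\int_{\lambda>b}\lambda\,dN_\mu(\lambda)=L(b)+bD_b.
$$

\begin{lem}\label{lem:conc}
Let $B$ be a cube of side $u^2$. For every $b$,
$$
\lim_{u\to\infty}\E\Big(\frac{\Phi_b(1,u,B)}{u|B|}-L(b)\Big)^+=0.
$$
\end{lem}
\begin{proof}
Given $\eta>0$, choose $n_0$ and a cube $\Lambda_0$ with $\E\Phi_b(0,n_0,\Lambda_0)<(L(b)+\eta)n_0|\Lambda_0|$. Tile $\Z^{1+k}$ by translates of $[0,n_0)\times\Lambda_0$. By subadditivity in space and \eqref{eq:subadd}, $\Phi_b(1,u,B)$ is at most $C_bn_0|B^{Ru}|$ plus the sum of the values of $\Phi_b$ on the tiles meeting $[0,u]\times B^{Ru}$. Average this bound over the translates of the tiling and divide by $u|B|$. Since $|B^{Ru}|/|B|\to1$, the mean ergodic theorem shows that the result converges in $L^1$ to a constant smaller than $L(b)+\eta$.
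\end{proof}

\section{Dimension estimate I: the upper bound}\label{sec:upper}

The following is the argument of \cite{DO,Led}, carried out per site.

\begin{prop}\label{prop:upper}
We have $\limsup_{t\to\infty}h_\mu(t)/t\le\dim_L(\mu)$.
\end{prop}
\begin{proof}
Fix $a>0$ and $u\ge1$. Let $t$ be large in terms of $a$ and $u$, let $\Lambda$ be large, and put $\epsilon=e^{-t-au}$. Condition on $\omega$ and on the $P_t$-cylinder of $x_0$ on $\Lambda^{Ru}$. Let $A$ be the derivative of $x_u|_\Lambda$ at the center of this cylinder.

By uniform continuity of the derivative, $x_u|_\Lambda$ lies within maximum distance $\epsilon$ of a known translate of the image under $A$ of a Euclidean ball of radius $e^{-t}\sqrt{2m|\Lambda|}$. This ellipsoid is covered by $\exp(\Phi(e^{au}A)+C|\Lambda|)$ Euclidean balls of radius $\epsilon\sqrt{2m|\Lambda|}$. By comparison of volumes, the $\epsilon$-neighborhood of each ball meets at most $C^{|\Lambda|}$ cylinders of $P_{t+au}$. Also $e^{au}\|A-A_{0,u}[\Lambda]\|\le1$, so $\Phi(e^{au}A)\le\Phi_{-a}(0,u,\Lambda)+m|\Lambda|$. By stationarity,
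$$
h_\mu(t+au)\le h_\mu(t)+\phi_u(-a)+C.
$$
Therefore $\limsup h_\mu(t)/t\le(\phi_u(-a)+C)/(au)$. Let $u\to\infty$ and take the infimum over $a$.
\end{proof}

\section{Dimension estimate II: chains of minors}\label{sec:chains}

Let $u\ge2$, let $n$ be a positive multiple of $u$, and let $\Lambda$ be a cube of side $s$. Put $V=\Lambda^{\sqrt s}$. The cube $\Lambda$ is always chosen after all other parameters. Thus $|V|=(1+o(1))|\Lambda|$, and $V$ contains all sites considered below.

Tile $\Z^k$ by a grid of cubes $B$ of side $u^2$, and put $B^\circ=\{i:\{i\}^{Ru}\subset B\}$. A \emph{cell} is a set $c=[p,p+u)\times B$, where $p\in\{0,u,\dots,n-u\}$ and $B$ meets $\Lambda^{Rn}$. Its volume is $|c|=u|B|$.

A \emph{chain} consists of sets of slots $J_0,J_u,\dots,J_n$ and $I_0,I_u,\dots,I_{n-u}$, all of the same cardinality $r$, with the following structure.
\begin{enumerate}
\item The set $J_p$ lies over $\Lambda^{R(n-p)}$.
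\item There is a bijection $\pi_p:I_p\to J_p$ which moves sites by at most $R$.
\item For a cell $c=[p,p+u)\times B$, let $J_c$ be the part of $J_{p+u}$ over $B^\circ$. Let $J_p^*$ be the part of $J_{p+u}$ lying in no $J_c$. Then $I_p$ is partitioned into sets $I_c$ and $I_p^*$, in such a way that the minors of $A_{p+1,p+u}$ on $(J_c,I_c)$ and on $(J_p^*,I_p^*)$ are nonzero.
\end{enumerate}
We think of $J_p$ and $I_p$ as the positions of $r$ particles at times $p$ and $p+1$. By finite range, $I_c$ and $\pi_pI_c$ lie over $B$. The \emph{gain} of the cell $c$ is
$$
g_c=\log|\det(A_{p+1,p+u})_{J_cI_c}|.
$$

\begin{lem}\label{lem:chain}
Let $b$ be regular and $\eta>0$. The following holds for all large $u$, all $n$, all large $\Lambda$ and every position of the grid. There is a chain, depending measurably on $(x_j,\omega_j)_{j\ge0}$, such that $\E r\ge(D_b-\eta)|\Lambda|$ and the expected proportion of cells with $g_c<(\chi_b-\eta)|c|$ is at most $\eta$.
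\end{lem}
\begin{proof}
Choose a minor of $e^{-bn}A_{0,n}[\Lambda]$ of largest modulus, with rows $J_n$ and columns $J_0$. By \eqref{eq:Phi}, the logarithm of its modulus is at least $\Phi_b(0,n,\Lambda)-C|V|$. Expand it by the Cauchy--Binet formula at all the times $p$ and $p+1$, and keep a largest term. There are at most $2^{m|V|}$ choices at each time. This defines the sets $J_p$ and $I_p$. The minors $\det(A_{p,p+1})_{I_pJ_p}$ are nonzero, which gives the bijections $\pi_p$, and they have modulus at most $e^{C|V|}$.

Next take the Laplace expansion of $\det(A_{p+1,p+u})_{J_{p+u}I_p}$ along the groups of rows $J_c$ and $J_p^*$, and keep a largest term. In a nonzero term $I_c$ lies over $B$. Such a term is therefore determined by $I_p^*$, and there are at most $2^{m|V|}$ of them. Since $|J_p^*|\le C|V|/u$, the minor on $(J_p^*,I_p^*)$ has modulus at most $e^{C|V|}$. We have obtained a chain with
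\begin{equation}\label{eq:totalgain}
\sum_c(g_c-bu|J_c|)\ge\Phi_b(0,n,\Lambda)-C_b\frac nu|V|.
\end{equation}

Choose a cell $c$ uniformly at random, and put $G=g_c/|c|$ and $\rho=|J_c|/|B|\in[0,m]$. The limits below are as $u\to\infty$, with $n$ arbitrary and $\Lambda$ large enough. Since $\E\Phi_b(0,n,\Lambda)\ge nL(b)|\Lambda|$, inequality \eqref{eq:totalgain} gives
$$
\E(G-b\rho)\ge L(b)-o(1).
$$
For every $b'$, \eqref{eq:Phi} gives $g_c-b'(u-1)|J_c|\le\Phi_{b'}(p+1,p+u,B)$. By Lemma \ref{lem:conc},
$$
\E\big(G-b'\rho-L(b')\big)^+\to0.
$$
Taking $b'=b$, we get $G-b\rho\to L(b)$ in $L^1$. It follows that
$$
\E\big((b-b')\rho+L(b)-L(b')\big)^+\to0
$$
for every $b'$. Taking $b'$ close to $b$ on either side shows that $\rho\to D_b$ in $L^1$. Hence $G\to\chi_b$ in $L^1$. Finally, for each $p$, the number $r$ is at least the sum of $|J_c|$ over the cells starting at time $p$. Both assertions follow.
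\end{proof}

\section{Dimension estimate III: the cost of approaching an orbit}\label{sec:cost}

We now consider two solutions $(x_j)_{j\ge0}$ and $(x'_j)_{j\ge0}$ of \eqref{eq:dyn} with the same noise. A pair of laws $(\PP,\QQ)$ for them is \emph{admissible} if
\begin{itemize}
\item under $\PP$, the variables $\omega_{j,i}$, $j\ge0$, are independent of law $\nu$, and independent of $(x_0,x_0')$;
\item under $\QQ$, the process $(x_j,\omega_j)_{j\ge0}$ is the stationary process of $\mu$;
\item the relative entropy $\KK=\E_\QQ\log\frac{d\QQ}{d\PP}$ is finite.
\end{itemize}
We shall use the standard entropy inequality
\begin{equation}\label{eq:DV}
\E_\QQ Y\le\KK+\log\E_\PP e^Y.
\end{equation}

Define the \emph{depth} $\ell$, its local minimum $\tilde\ell$ and the \emph{jump} $Z$ by
$$
\ell_{j,i}=-\log|x_{j,i}-x'_{j,i}|,\qquad
\tilde\ell_{j,i}=\min_{i'\in i+U}\ell_{j,i'},\qquad
Z_{j,i}=(\ell_{j+1,i}-\tilde\ell_{j,i})^+.
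$$
If $\tilde\ell_{j,i}=\infty$, we put $Z_{j,i}=0$. For a set $J$ of slots, $\ell_j(J)$ denotes the sum of $\ell_{j,i}$ over $(i,l)\in J$. The same notation is used for other functions of the site.

Since $f$ is Lipschitz,
\begin{equation}\label{eq:lip}
\ell_{j+1,i}\ge\tilde\ell_{j,i}-C.
\end{equation}
Under $\PP$, given the past up to time $j$, the jumps $Z_{j,i}$ at different sites are independent. By (N), each exceeds $s>0$ with probability at most $Ce^{-ms}$. So for $\theta\in(0,1)$ there is $\kappa_\theta>0$ with
\begin{equation}\label{eq:jump}
\E_\PP\big[e^{\theta mZ_{j,i}}\,\big|\,x_j,x_j'\big]\le e^{\theta\kappa_\theta}.
\end{equation}

Fix $t\in(0,\infty]$. All errors will be measured against
$$
\beta=\KK+n|V|+\E_\QQ\sum_{i\in V}\min(\ell_{0,i},t),
$$
which we assume to be finite. The \emph{oscillation} of a box $[p,p')\times B$ means the oscillation of $\min(\ell,t)$ on $[p,p']\times B$.

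\begin{lem}\label{lem:osc}
We have $\E_\QQ\sum_{[0,n)\times V}Z\le C\beta$. For any family of disjoint boxes in $[0,n)\times V$, the $\QQ$-expectation of the sum of their oscillations is at most $C\beta$.
\end{lem}
\begin{proof}
The first assertion follows from \eqref{eq:DV} and \eqref{eq:jump} with $\theta=\frac12$. Put $\bar\ell=\min(\ell,t)$ and $d=\bar\ell-\min(\tilde\ell,t)\ge0$. Then $\bar\ell_{j+1,i}\le\bar\ell_{j,i}-d_{j,i}+Z_{j,i}$. Since $\bar\ell\ge0$,
$$
\sum_{j<n}d_{j,i}\le\bar\ell_{0,i}+\sum_{j<n}Z_{j,i}.
$$
For adjacent sites, $|\bar\ell_{j,i}-\bar\ell_{j,i'}|\le d_{j,i}+d_{j,i'}$. By \eqref{eq:lip}, $|\bar\ell_{j+1,i}-\bar\ell_{j,i}|\le d_{j,i}+Z_{j,i}+C$. So the oscillation of a box is at most $C$ times the sum of $d+Z+1$ over that box.
\end{proof}

We next assign a cost to each cell. Put $T=u|c|=u^{2k+2}$, and let $S_0$ be a large number depending on $u$. Call the cell $c=[p,p+u)\times B$ \emph{flat} if $\ell$ is finite, is at least $S_0$, and varies by at most $T$ on $[p,p+u]\times B$. Let $Y_c$ be the largest of the following numbers:
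\begin{enumerate}
\item[(a)] $0$;
\item[(b)] $m\sum_cZ-\kappa_\theta|c|$;
\item[(c)] if $c$ is flat, the numbers
$$
\ell_{p+u}(J)-\tilde\ell_p(I)+\log|\det(A_{p+1,p+u})_{JI}|,
$$
where $J$ lies over $B^\circ$ and the minor has modulus at least $e^{-T}$.
\end{enumerate}

\begin{lem}\label{lem:cost}
For all large $u$ one can choose $S_0$ so that, for every admissible pair,
$$
\theta\,\E_\QQ\sum_cY_c\le\KK+C\frac{\log u}u\,n|V|.
$$
\end{lem}
\begin{proof}
Fix a cell $c=[p,p+u)\times B$. Write $A=A_{p+1,p+u}$ and $\ell^*=\min_{i\in B}\ell_{p,i}$. If $S_0\le\ell_{p,i}<\infty$ for all $i\in B$, define
$$
X_c=\sum_{I,J}|\det A_{JI}|\,e^{-\tilde\ell_p(I)}\prod_{(i,l)\in J}\exp\min(\ell_{p+u,i},\ell^*+T),
$$
where the sum is over the minors allowed in (c). Otherwise put $X_c=0$. Let $X'_c$ be the exponential of $\theta$ times the number in (b). Then
\begin{equation}\label{eq:split}
e^{\theta Y_c}\le1+X_c+X'_c.
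\end{equation}
Since $J$ lies over $B^\circ$, the variable $X_c$ depends only on $(x_p,x_p')$ and on the noise inside $c$. We claim that
\begin{equation}\label{eq:claim}
\E_\PP[X_c\,|\,x_p,x_p']\le(CT)^{m|B|}.
\end{equation}

To prove this, fix the noise at times later than $p$. Let $B_1=(B^\circ)^{R(u-1)}$, so that $B_1+U\subset B$. Then $X_c$ is a function of
$$
y=x_{p+1}|_{B_1},\qquad v=(x'_{p+1}-x_{p+1})|_{B_1},
$$
and the minors $\det A_{JI}$ depend only on $y$. By (N) and \eqref{eq:lip}, the pair $(y,v)$ has density at most $\prod_{i\in B_1}Ce^{m\tilde\ell_{p,i}}$, and $|v_i|\le Ce^{-\tilde\ell_{p,i}}$.

Fix $y$, an allowed pair $(I,J)$, and the coordinates of $v$ outside $I$. Consider the map
$$
v_I\longmapsto z=(x'_{p+u}-x_{p+u})_J
$$
on the box defined by the above bounds on $v$. Its derivative tends to $A_{JI}$ uniformly as $S_0\to\infty$. The norm of $A_{JI}^{-1}$ is bounded in terms of $u$, because $|\det A_{JI}|\ge e^{-T}$. So for large $S_0$ the map is injective, and its Jacobian is at least $\frac12|\det A_{JI}|$. Every coordinate of $z$ has modulus at most $e^{Cu-\ell^*}$, and $e^{\ell_{p+u,i}}\le|z_{(i,l)}|^{-1}$. Hence the integral over $v_I$ of the term of $X_c$ indexed by $(I,J)$ is at most
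$$
2e^{-\tilde\ell_p(I)}\Big(\int_{|s|\le e^{Cu-\ell^*}}\min(|s|^{-1},e^{\ell^*+T})\,ds\Big)^{|J|}
=2e^{-\tilde\ell_p(I)}\big(2(1+T+Cu)\big)^{|J|}.
$$
The factor $e^{-\tilde\ell_p(I)}$ and the integration over the remaining coordinates of $v$ cancel the bound on the density, up to a factor $C^{|B|}$. Integrating over $y$ and summing over at most $4^{m|B|}$ pairs $(I,J)$ proves \eqref{eq:claim}.

Now multiply \eqref{eq:split} over the cells starting at time $p$ and expand the product. In a given term, condition on the past up to time $p$ and on all the noise in the cells which contribute a factor $X_c$. Applying \eqref{eq:jump} at successive times, we see that the product of the factors $X'_c$ has conditional expectation at most $1$. The factors $X_c$ are independent given the past. By \eqref{eq:claim} and induction on $p$,
$$
\log\E_\PP\exp\Big(\theta\sum_cY_c\Big)\le\frac nu\,m|V|\log(CT).
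$$
The lemma follows from \eqref{eq:DV}.
\end{proof}

We now sum these costs along a chain.

\begin{prop}\label{prop:drift}
Let $b$ be regular and $\eta>0$. For every large $u$ there is $S$ such that the following holds for all positive multiples $n$ of $u$, all large $\Lambda$, all admissible pairs and all $t\in(0,\infty]$.

Let $\psi:[0,\infty]\to[0,1]$ be $\frac1S$-Lipschitz on $[0,\infty)$ and vanish outside $(S,t-S)$. Put $\varphi(s)=\int_0^s\psi$. Let $\gamma\ge0$, and suppose that $\QQ$-almost surely $\varphi(\ell_{n,i})\ge\gamma$ for all $i\in\Lambda$. Then
\begin{equation}\label{eq:drift}
(D_b-\eta)\gamma|\Lambda|+\chi_b\,\E_\QQ\sum_{[0,n)\times\Lambda}\psi(\ell)
\le\KK+m\,\E_\QQ\sum_{i\in V}\varphi(\ell_{0,i})+\eta\beta.
\end{equation}
\end{prop}
\begin{proof}
Choose $\theta<1$ with $\theta^{-1}\le1+\eta/2$, and then a small $\eta'\in(0,\min(\eta,1))$. Let $u$ be large and put $S=S_0+T^2$.

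Let $\Gamma$ be the set of sites of $V$ within distance $Ru$ of a site lying in no $B^\circ$. A given site belongs to $\Gamma$ for a proportion at most $C/u$ of the positions of the grid. By Lemma \ref{lem:osc}, we can fix the grid so that
\begin{equation}\label{eq:margin}
\E_\QQ\sum_{[0,n)\times\Gamma}Z\le C\beta/u.
\end{equation}
Take the chain given by Lemma \ref{lem:chain} for $b$ and $\eta'$. That lemma holds under $\QQ$ by admissibility. Write $\varphi_{j,i}=\varphi(\ell_{j,i})$. For a cell $c$ starting at time $p$, put
$$
\partial_c=\varphi_{p+u}(J_c)-\varphi_p(\pi_pI_c),\qquad\Psi_c=\sum_c\psi(\ell).
$$

Expanding a nonzero minor of a product into one-step minors, we find paths which join its columns to its rows. These paths move by at most $R$ at each step, and no two of them occupy the same slot at the same time. Since $\varphi$ is nondecreasing and $1$-Lipschitz, we have $\varphi_{j+1,i}\le\varphi_{j,i'}+Z_{j,i}$ for $i'\in i+U$. Therefore
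\begin{equation}\label{eq:paths}
\partial_c\le m\sum_cZ,\qquad
\varphi_{p+u}(J_p^*)-\varphi_p(\pi_pI_p^*)\le m\sum_{[p,p+u)\times\Gamma}Z.
\end{equation}

Call $c$ \emph{bad} if $g_c<(\chi_b-\eta')|c|$ or if its oscillation exceeds $T$, and \emph{good} otherwise. By Lemmas \ref{lem:chain} and \ref{lem:osc}, the expected total volume of the bad cells is at most $(\eta'+C/u)\beta$. For a bad cell, \eqref{eq:paths} and (b) give
\begin{equation}\label{eq:bad}
\partial_c+\chi_b\Psi_c\le Y_c+(\kappa_\theta+|\chi_b|)|c|.
\end{equation}
For a good cell we claim that
\begin{equation}\label{eq:good}
\partial_c+\chi_b\Psi_c\le Y_c+(\eta'+C_b/u)|c|.
\end{equation}
Consider the smallest interval containing the values of $\min(\ell,t)$ on $[p,p+u]\times B$. If it misses $(S,t-S)$, then $\partial_c=\Psi_c=0$. Otherwise $S_0\le\ell<t$ there, so $c$ is flat. Let $\psi_c$ be a value of $\psi$ on this interval. We have $g_c\ge-T$ for large $u$, and $\tilde\ell_p(I_c)\le\ell_p(\pi_pI_c)$. So (c) gives
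\begin{align*}
\partial_c&\le\psi_c\big(\ell_{p+u}(J_c)-\ell_p(\pi_pI_c)\big)+m|B|T^2/S\\
&\le\psi_c(Y_c-g_c)+m|B|\\
&\le Y_c-\psi_c(\chi_b-\eta')|c|+m|c|/u.
\end{align*}
Since $\big|\Psi_c-\psi_c|c|\big|\le|c|T/S$, this proves \eqref{eq:good}.

Sum \eqref{eq:bad}, \eqref{eq:good} and the second inequality of \eqref{eq:paths}. The increments of $\varphi$ telescope. By Lemma \ref{lem:cost} and \eqref{eq:margin},
$$
\E_\QQ\Big[\varphi_n(J_n)-\varphi_0(J_0)+\chi_b\sum_c\Psi_c\Big]
\le\theta^{-1}\KK+C_{\theta,b}\Big(\eta'+\frac{\log u}u\Big)\beta.
$$
Now $\varphi_n(J_n)\ge\gamma r$ and $\varphi_0(J_0)\le m\sum_{i\in V}\varphi_{0,i}$. Moreover, $\sum_c\Psi_c$ differs from $\sum_{[0,n)\times\Lambda}\psi(\ell)$ by $o(n|\Lambda|)$. For small $\eta'$ and large $u$ we obtain \eqref{eq:drift}.
\end{proof}

\section{The Kaplan--Yorke formula}\label{sec:formula}

We apply Proposition \ref{prop:drift} twice, with the following choice of laws. Let $\GG$ be either $\sigma(\omega)$ or $\sigma(\omega_j:j\ge0)$. Let $\zeta$ be a function of $(x_j)_{j\ge0}$ with finitely many values. Under $\PP$, let $x$ and $x'$ be copies of the stationary process which are conditionally independent given $\GG$. Under $\QQ$, let them be conditionally independent given $\GG$ and $\zeta$. Then $d\QQ/d\PP$ is the indicator of $\{\zeta(x)=\zeta(x')\}$, divided by the conditional probability of this common value given $\GG$. So the pair is admissible, and
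$$
\KK=H(\zeta|\GG).
$$
It remains admissible if time is counted from any $j_0\ge0$, because the conditional law of $x_{j_0}$ given $\GG$ depends only on the earlier noise.

The first application shows that positive exponents produce entropy. In finite dimension this is contained in the entropy formula of \cite{LY2}.

\begin{lem}\label{lem:positive}
Suppose that $N_\mu((0,\infty))>0$. Then there is $s$ such that the $P_s$-names $\xi_Q$ of $x$ on space-time boxes $Q$ satisfy
$$
h:=\inf_Q\frac{H(\xi_Q|\omega)}{|Q|}>0.
$$
\end{lem}
\begin{proof}
Choose a regular $b>0$ with $\chi_b>0$, and put $\eta=\min(1,\chi_b/2)$. Let $u$ and $S$ be given by Proposition \ref{prop:drift}. Take $t=\infty$, $\gamma=0$, $s=2S$, and a function $\psi$ which equals $1$ on $[s,\infty)$. Use $\GG=\sigma(\omega_j:j\ge0)$ and $\zeta=\xi_{[0,n)\times\Lambda}$.

Under $\PP$, the configurations $x_0$ and $x_0'$ are independent. By \eqref{eq:density}, $\E_\PP\exp(\frac12\sum_{i\in V}\ell_{0,i})\le C^{|V|}$. Hence \eqref{eq:DV} gives
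$$
\E_\QQ\sum_{i\in V}\ell_{0,i}\le2\KK+C|V|.
$$
Under $\QQ$ all depths are finite, and $\psi(\ell)=1$ on $[0,n)\times\Lambda$. So \eqref{eq:drift} gives
$$
\chi_bn|\Lambda|\le C\KK+C|V|+\tfrac12\chi_bn|V|.
$$
Thus
\begin{equation}\label{eq:pos}
\liminf_{n\to\infty}\ \lim_\Lambda\frac{H(\xi_{[0,n)\times\Lambda}|\GG)}{n|\Lambda|}>0.
\end{equation}
Fix a box $Q$ and cover $[0,n)\times\Lambda$ by a tiling with translates of $Q$. By stationarity and martingale convergence, the entropy given $\GG$ of the name on a translate at time $j$ tends to $H(\xi_Q|\omega)$ as $j\to\infty$. So the left-hand side of \eqref{eq:pos} is at most $H(\xi_Q|\omega)/|Q|$.
\end{proof}

We can now prove the main result.

\begin{thm}\label{thm:main}
Let $\mu$ be an ergodic stationary state of a lattice system \eqref{eq:dyn} satisfying {\rm(N)}. Suppose that $N_\mu((0,\infty))>0$ or that $N_\mu(\{0\})=0$. Then
$$
\lim_{t\to\infty}\frac{h_\mu(t)}t=\dim_L(\mu).
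$$
\end{thm}
\begin{proof}
By Proposition \ref{prop:upper}, only the lower bound is needed. If $N_\mu([0,\infty))=0$, then $\dim_L(\mu)=0$. So we assume that $N_\mu((0,\infty))>0$, and take $s$, $\xi$ and $h$ from Lemma \ref{lem:positive}.

\smallskip
\emph{Step 1: choice of parameters.} Fix $\epsilon\in(0,1)$ and put $K=\max(1,2m/(\epsilon h))$. For $v\ge0$,
$$
\sup_{b\ \rm regular}(D_b+v\chi_b)=\int(1+v\lambda)^+\,dN_\mu(\lambda)\ge\dim_L(\mu).
$$
Indeed, let $b\to-1/v$ if $v>0$, and let $b\to-\infty$ if $v=0$. By compactness there is a finite set $F$ of regular values with
\begin{equation}\label{eq:finite}
\max_{b\in F}(D_b+v\chi_b)\ge\dim_L(\mu)-\epsilon\quad\text{for all }v\in[0,2K].
\end{equation}
Choose $u$ and $S$ for which Proposition \ref{prop:drift} holds with $\eta=\epsilon/K$ for all $b\in F$. By Theorem \ref{thm:SMB} with $\GG=\sigma(\omega)$, there is a multiple $q$ of $u$ such that space-time cubes $Q$ of side $q$ satisfy
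\begin{equation}\label{eq:q}
\E\big|\iota_Q-h|Q|\big|+\log2\le\epsilon h|Q|.
\end{equation}

Let $t$ be large, and let $n\in[Kt,2Kt]$ be a multiple of $q$. Let $\Lambda$ be a large cube whose side is a multiple of $q$. Use the pair $(\PP,\QQ)$ defined by $\GG=\sigma(\omega)$ and $\zeta=P_t(x_n|_\Lambda)$. Then
$$
\KK=(h_\mu(t)+o(1))|\Lambda|,\qquad\KK\le2mt|\Lambda|\le\epsilon hn|\Lambda|,\qquad\beta\le Cn|\Lambda|.
$$
Under $\QQ$ we have $\ell_{n,i}\ge t$ for all $i\in\Lambda$.

\smallskip
\emph{Step 2: at some earlier time the orbits are far apart at most sites.} Tile $O=[0,n)\times\Lambda$ by cubes $Q$ of side $q$. Let $\xi'$ denote the names of $x'$, and put $a_Q=\QQ(\xi_Q=\xi'_Q)$. By conditional independence,
$$
H_\QQ(\xi_O|\omega,x')=H(\xi_O|\omega,\zeta)\ge h|O|-\KK\ge(1-\epsilon)h|O|.
$$
For an upper bound, compare the conditional law of $\xi_Q$ given $(\omega,\xi_Q')$ with the average of two laws: the point mass at $\xi'_Q$, and the conditional law of $\xi_Q$ given $\omega$. Gibbs' inequality and \eqref{eq:q} give
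$$
H_\QQ(\xi_Q|\omega,\xi'_Q)\le\log2+\E_\QQ\big[1_{\{\xi_Q\ne\xi'_Q\}}\iota_Q\big]\le(1-a_Q+\epsilon)h|Q|.
$$
Summing over $Q$, we find that the average of the numbers $a_Q$ is at most $2\epsilon$.

Call $Q$ \emph{deep} if $\ell>\sqrt t$ at some point of $Q$. For a deep cube, at least one of the following holds:
\begin{itemize}
\item $\xi_Q=\xi'_Q$;
\item the oscillation of $Q$ exceeds $\sqrt t/2$;
\item some $x_{j,i}$ with $(j,i)\in Q$ is within $e^{-\sqrt t/2}$ of the boundary of $P_s$.
\end{itemize}
By Lemma \ref{lem:osc}, the expected proportion of cubes of the second kind is at most $Cq^{k+1}/\sqrt t$. By \eqref{eq:density}, the expected proportion of the third kind also tends to zero as $t\to\infty$, uniformly in $\Lambda$. So for large $t$ the expected proportion of deep cubes is at most $3\epsilon$. In particular, there is a multiple $j_0<n$ of $q$ with
\begin{equation}\label{eq:far}
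\E_\QQ\#\{i\in V:\ell_{j_0,i}>\sqrt t\}\le4\epsilon|\Lambda|.
\end{equation}

\smallskip
\emph{Step 3: the cost between the times $j_0$ and $n$.} Let $\psi$ vanish outside $(\sqrt t,t-\sqrt t)$, equal $1$ on $[2\sqrt t,t-2\sqrt t]$, and be affine on the two remaining intervals. For large $t$, Proposition \ref{prop:drift} applies on the time interval $[j_0,n]$ with $\gamma=t-4\sqrt t$. Put
$$
v=\frac1{t|\Lambda|}\,\E_\QQ\sum_{[j_0,n)\times\Lambda}\psi(\ell)\in[0,2K].
$$
This number does not depend on $b$. Since $\varphi\le t$ and $\varphi=0$ on $[0,\sqrt t]$, inequalities \eqref{eq:drift} and \eqref{eq:far} give
$$
(D_b-\eta)\Big(1-\frac4{\sqrt t}\Big)+v\chi_b\le\frac{\KK}{t|\Lambda|}+4m\epsilon+C\eta K
$$
for every $b\in F$. By \eqref{eq:finite}, for all large $t$ and then all large $\Lambda$,
$$
\frac{\KK}{t|\Lambda|}\ge\dim_L(\mu)-C\epsilon.
$$
Letting $\Lambda$ grow, we get $h_\mu(t)/t\ge\dim_L(\mu)-C\epsilon$ for all large $t$. The constant $C$ does not depend on $\epsilon$, so the theorem follows.
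\end{proof}

Together with Lemma \ref{lem:BK}, this evaluates the quantities in the variational principles of \cite{Shi}.

\begin{cor}
In the setting of Theorem \ref{thm:main}, let $k=1$ and let $\mu$ be ergodic for the shift. Then for every $\delta\in(0,1)$, almost every $\omega$ and $\mu_\omega$-almost every $x$,
$$
\lim_{\epsilon\to0}\frac{h^{BK}_{\mu_\omega}(x,\epsilon)}{\log\frac1\epsilon}
=\lim_{\epsilon\to0}\frac{h^K_{\mu_\omega}(\epsilon,\delta)}{\log\frac1\epsilon}=\dim_L(\mu).
$$
In particular, every compact set of positive $\mu_\omega$-measure has lower metric mean dimension at least $\dim_L(\mu)$.
\end{cor}

\begin{ex}\label{ex:noise}
Let $f_0:M^U\to M$ be any $C^1$ map and let $\alpha>0$. For $y\in M^U$, let $e(y)$ be the vector of the numbers $\cos2\pi y_l$ and $\sin2\pi y_l$, where $y_l$ runs over the scalar coordinates of $y$. Put
$$
f(w,y)=f_0(y)+\alpha\big(w^0+w^1e(y)\big)\pmod{\Z^m},
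$$
where the vector $w^0$ and the matrix $w^1$ have independent entries, uniform in $[-1,1]$.

Some entry of $e(y)-e(y')$ has modulus at least $|y-y'|$. So the difference $f(w,y)-f(w,y')$, which depends only on $w^1$, has density at most $C_\alpha|y-y'|^{-m}$. Given $w^1$, the variable $f(w,y)$ has density at most $C_\alpha$. Thus (N) holds for every $\alpha>0$.

For instance, let $m=2$. Let $f_0$ be any map within $C^1$-distance $\alpha$ of $y\mapsto(2y_0^{(1)},0)$, where $y_0^{(1)}$ is the first coordinate at the central site and $\alpha$ is small. Then $A_{0,1}$ is within $C\alpha$ of the operator which acts by ${\rm diag}(2,0)$ at each site. An invariant cone gives $N_\mu((0,\infty))\ge1$. For $a=\log\frac1\alpha$ we have $L(-a)\le\phi_1(-a)\le a+C$. So the sample measures of every ergodic stationary state have a dimension per site, and it lies between $1$ and $1+C/\log\frac1\alpha$. By \eqref{eq:density}, the state $\mu$ itself has dimension $2$ per site.
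\end{ex}

\section{Discussion on the noise and the order of limits}

Theorem \ref{thm:main} allows any density of zero exponents when there are positive ones. The only case it excludes is that $N_\mu$ is carried by $(-\infty,0]$ and has an atom at $0$.

Some hypothesis of genericity is needed, since the Kaplan--Yorke formula fails for suitable products of deterministic maps. Condition (N) asks the noise to act on the difference of two orbits, so purely additive noise does not satisfy it. Also, we have computed the limit for each stationary state separately, whereas the variational principles take a supremum over measures first. This leaves two problems.

\smallskip
\noindent{\bf Problem 1.} Does Theorem \ref{thm:main} hold for a typical map $f_0$ with additive noise only?

\smallskip
\noindent{\bf Problem 2.} Suppose that (N) holds and that every ergodic stationary state has positive exponents. Is it true that
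$$
\lim_{t\to\infty}\ \sup_\mu\frac{h_\mu(t)}t=\sup_\mu\dim_L(\mu),
$$
where $\mu$ runs over the ergodic stationary states?

\end{document}
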